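\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}

\title{Finite descent and Galois sections for modular curves over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\Sel}{\widehat{\mathrm{Sel}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dem}{\paragraph{Proof:}}
\newcommand{\rem}{\paragraph{Remark:}}
\newcommand{\rems}{\paragraph{Remarks:}}
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}
\maketitle

\subsection*{Introduction}

Let $K$ be a number field with absolute Galois group $\Gamma_K$. All curves below are smooth, projective and geometrically connected. If $X/K$ is a curve of genus at least $2$, then every point of $X(K)$ splits the exact sequence
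\begin{equation}\label{fund}
1\to\pi_1(\overline X)\to\pi_1(X)\to\Gamma_K\to1,
\end{equation}
and the splitting is well defined up to conjugation by $\pi_1(\overline X)$. According to Grothendieck's \emph{section conjecture} \cite{letter}, each conjugacy class of sections comes from exactly one rational point. The \emph{birational section conjecture} asks that every section of $\Gamma_{K(X)}\to\Gamma_K$ take its values in the decomposition group of a rational point. Both are closely tied to \emph{Stoll's conjecture} \cite[\S9]{stoll}, a strong form of a question of Scharaschkin and Skorobogatov: the Brauer--Manin set of $X$, taken up to connected components at infinity, is equal to $X(K)$.

Stoll proved his conjecture for curves with a nonconstant map to an abelian variety $A/K$ such that $A(K)$ is finite and $\Sha(A/K)$ has no nonzero divisible element \cite[Theorem~8.6]{stoll}. This covers $X_0(N)$ and $X_1(N)$ over $\Q$. For these curves over $\Q$ the birational section conjecture follows by Harari--Stix \cite{hs}, and the section conjecture follows from the proof of its $p$-adic analogue in the preprint \cite{openai}. Zhou \cite{zhou}, building on Steklov \cite{steklov}, treats the Fermat curves over $\Q$ by applying Stoll's theorem to an \'etale cover. All these results need an abelian variety as above over the ground field itself. As far as we know, none is available over a general number field, and over such a field no curve with a rational point was known to satisfy any of the three conjectures.

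\medskip

We prove Stoll's conjecture for $X_1(N)$ over \emph{every} number field $K$, as soon as $N$ exceeds a bound that depends only on $d=[K:\Q]$; see Theorem~\ref{main}. It is enough that $N$ have a prime factor larger than $C_\eps d^{4+\eps}$. The same holds for $X_0(N)$ if $d$ is odd. Nothing is assumed about Mordell--Weil or Tate--Shafarevich groups over $K$. For these curves, and for all curves that dominate them, we deduce the birational section conjecture and the section conjecture for sections that come from points everywhere locally. Together with \cite{openai} this gives the full section conjecture; see Theorem~\ref{sections} and Corollary~\ref{full}. The preprint \cite{openai} is used only in that corollary.

As in the work of Kamienny \cite{kamienny} and Merel \cite{merel} on torsion points, we add up the $d$ conjugates of a point in a quotient of the Jacobian that has rank zero over $\Q$. For a rational point one can then work at a single prime, near a cusp. For an adelic point this is not enough, and we have to control entire fibres of the summation map. This is done over $\C$ in Section~\ref{complex}, which is the main part of the paper.

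\subsection*{Reminder on finite descent}

For a curve $X/K$ of positive genus, let $X(\bA_K)_\bullet$ be the product of the sets $X(K_v)$ for finite $v$ and $\pi_0(X(K_v))$ for real $v$. The Brauer--Manin set $X(\bA_K)^{\Br}_\bullet$ consists of the points that survive all torsors under finite abelian group schemes \cite[Corollary~7.3]{stoll}. We call $X$ {\bf excellent} over $K$ if $X(\bA_K)^{\Br}_\bullet=X(K)$. We will use the following result \cite[Theorem~8.2]{stoll}.
\begin{enumerate}
\item[($\ast$)] Let $Z\subset X$ be a finite subscheme. If $P\in X(\bA_K)^{\Br}_\bullet$ and $P_v\in Z(K_v)$ for all finite $v$, then $P\in Z(K)$.
\end{enumerate}
Applying ($\ast$) to fibres, one sees that a curve with a nonconstant $K$-morphism to an excellent curve is excellent.

For an abelian variety $A/K$, let $\Sel(K,A)$ be the inverse limit of the $n$-Selmer groups. It is an extension of the Tate module of $\Sha(A/K)$ by $A(K)\otimes\widehat\Z$, so its torsion subgroup is that of $A(K)$. For each finite place $v$ it has a localization map to $A(K_v)$.

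Suppose that $X$ has a rational point, and let $\iota:X\to J$ be the corresponding embedding into the Jacobian. A {\bf Selmer point} of $X$ over $K$ is a family $P=(P_v)$, indexed by the finite places, such that $(\iota(P_v))$ is the localization of a class in $\Sel(K,J)$. The finite part of a point of $X(\bA_K)^{\Br}_\bullet$ is a Selmer point: it survives the pullback of multiplication by $n$ for every $n$, and the $n$-Selmer groups are finite. Selmer points are preserved by morphisms of curves and by extension of the ground field.

\subsection*{Reminder on the winding quotient}

Let $\cB(N)$ be the set of normalized newforms $f=\sum a_n(f)q^n$ of weight $2$ on $\Gamma_0(N)$. We identify $f$ with the differential $f\,dq/q$. Let $V_N$ be the span of the forms $f(rz)$, where $f\in\cB(M)$, $rM\mid N$ and $L(f,1)\ne0$. The last condition is invariant under Galois conjugation \cite{shimura}. So there is a quotient $A_N$ of $J_0(N)$ over $\Q$, with connected kernel, whose differentials pull back to $V_N$. The groups $A_N(\Q)$ and $\Sha(A_N/\Q)$ are finite by Kolyvagin--Logachev \cite{kl} and \cite{bfh}. Hence $\Sel(\Q,A_N)=A_N(\Q)$. For $d\ge1$ we consider the morphism
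\[
\alpha_N:X_0(N)^d\to A_N,\qquad (x_1,\dots,x_d)\mapsto\sum_j\,[x_j-\infty].
\]

Let $p$ be a prime, and let $w$ be the Atkin--Lehner involution of $X_0(p)$. It acts on $V_p$ by $-1$. For $p\nmid n$ let $t_n$ be the correspondence on $X_0(p)$ given by the cyclic isogenies of degree $n$. Both of its degrees are $\psi(n)=n\prod_{\ell\mid n}(1+1/\ell)$, and its eigenvalue on $f\in\cB(p)$ is
\begin{equation}\label{tn}
t_n(f)=\sum_{s^2\mid n}\mu(s)\,a_{n/s^2}(f).
\end{equation}


\section{Results on central values}

Put $\omega_f=1/(4\pi\langle f,f\rangle)$, where $\langle f,f\rangle$ is the integral of $|f|^2\,dx\,dy$ over a fundamental domain for $\Gamma_0(N)$. Put $D(m,n)=\sum_{e\mid(m,n)}e$, and let $\tau(n)$ be the number of divisors of $n$. Implied constants may depend on $\eps>0$, whose value may change from line to line. The first lemma is standard, and its proof follows Duke \cite{duke}.

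\begin{lem}\label{moment}
Let either $N$ be prime and $\kappa=1$, or $N=\ell^k$ with $\ell$ a fixed prime, $k\ge3$ and $\kappa=1-1/\ell$. For $m,n$ prime to $N$ we have
\[
\sum_{f\in\cB(N)}\omega_fL(f,1)\,a_m(f)a_n(f)=\kappa D(m,n)+O\big((mn)^{1+\eps}N^{-1/2+\eps}\big).
\]
If $N$ is prime, then also $\sum_{f\in\cB(N)}\omega_fL(f,1)^2\ll N^\eps$.
\end{lem}

\dem Let $\Delta_N(r,n)$ be the sum of $\omega_fa_r(f)\overline{a_n(f)}$ over an orthogonal basis of $S_2(\Gamma_0(N))$. Petersson's formula, Weil's bound for Kloosterman sums and the inequality $|J_1(x)|\le x/2$ give
\[
\Delta_N(r,n)=n\delta_{r,n}+O\big((r,n)^{1/2}\,rn\,N^{-3/2+\eps}\big).
\]
For prime $N$ all forms are new. For $N=\ell^k$ with $k\ge3$, the corresponding sum over $\cB(N)$ is $\Delta_N(r,n)-\ell^{-1}\Delta_{N/\ell}(r,n)$ if $\ell\nmid rn$, and is $0$ otherwise \cite{rouymi}. Therefore
\begin{equation}\label{pet}
\sum_{f\in\cB(N)}\omega_fa_r(f)a_n(f)=\kappa n\delta_{r,n}+O\big((r,n)^{1/2}\,rn\,N^{-3/2+\eps}\big)
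\end{equation}
for all $r$ and $n$, provided $\ell\nmid n$ in the second case. In particular $\sum\omega_f\ll1$.

If $\epsilon_f=\pm1$ is the root number, then for every $x>0$
\begin{equation}\label{afe}
L(f,1)=\sum_{r\ge1}\frac{a_r(f)}r\Big(e^{-2\pi r/x}+\epsilon_f\,e^{-2\pi rx/N}\Big).
\end{equation}
Take $x=N\log N$, so that the terms with $\epsilon_f$ add up to $O(N^{-6})$. Since $\sum_r(r,n)^{1/2}e^{-2\pi r/x}\le\tau(n)x$, formula (\ref{pet}) gives
\[
\sum_f\omega_fL(f,1)a_n(f)=\kappa e^{-2\pi n/x}+O\big(n^{1+\eps}N^{-1/2+\eps}\big)
=\kappa+O\big(n^{1+\eps}N^{-1/2+\eps}\big).
\]
The first assertion follows from the relation $a_ma_n=\sum_{e\mid(m,n)}e\,a_{mn/e^2}$.

For the second, take $x=\sqrt N$ in (\ref{afe}). Then (\ref{pet}) bounds the sum by a constant times
\[
\sum_r\frac{e^{-4\pi r/x}}r+N^{-3/2+\eps}\sum_{r,n}(r,n)^{1/2}e^{-2\pi(r+n)/x}\ll\log N+N^{-1/2+\eps}.
\]
\qed

\begin{lem}\label{weight}
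For every prime $p$ there is a real function $W$ on $\cB(p)$, vanishing on the forms with $L(f,1)=0$, such that
\begin{enumerate}
\item[(a)] $\sum_fW(f)^2\ll p^{-3/4+\eps}$;
\item[(b)] $\sum_fW(f)\,t_n(f)=\delta_{n,1}+O(n\,p^{-1/4+\eps})$ for $1\le n<p$.
\end{enumerate}
\end{lem}

\dem Let $B=p^{1/4}$ and let $\lambda$ be the Liouville function. Set
\[
c_m=\sum_{j\le B/m}\mu(j)\frac{\lambda(mj)}{mj},\qquad
R(f)=\sum_{m\le B}c_ma_m(f),\qquad W(f)=\omega_fL(f,1)R(f).
\]
We have $|c_m|\le(1+\log B)/m$ and $|a_m(f)|\le\tau(m)\sqrt m$, hence $R(f)^2\ll Bp^\eps$. Moreover $\omega_f\ll p^{-1+\eps}$ by \cite{hl}. So (a) follows from the second assertion of Lemma~\ref{moment}.

By M\"obius inversion, $\sum_{m\le B,\ e\mid m}c_m=\lambda(e)/e$ for $e\le B$. Lemma~\ref{moment} thus gives, for $n<p$,
\[
\sum_fW(f)a_n(f)=F(n)+O(Bn\,p^{-1/2+\eps}),\qquad F(n)=\sum_{e\mid n,\ e\le B}\lambda(e).
\]
By (\ref{tn}), the sum in (b) is $\sum_{s^2\mid n}\mu(s)F(n/s^2)+O(np^{-1/4+\eps})$. On the integers up to $B$, the function $F$ is the characteristic function of the squares. So for $n\le B$ the main term is $\delta_{n,1}$. For $n>B$ it is at most $\tau(n)^2\ll np^{-1/4+\eps}$ in absolute value.
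\qed


\section{Results over the complex numbers}\label{complex}

We begin with $X=X_0(p)$, where $p$ is a prime large enough for the genus $g$ to be at least $2$. By a {\bf correspondence} we mean here an irreducible curve $\Theta\subset X\times X$ over $\C$ whose projections $p_1,p_2$ are both finite. Let $m$ and $m'$ be their degrees. Then $\Theta$ acts on divisors by $p_{2*}p_1^*$ and on differentials by $p_{1*}p_2^*$, computed on the normalization.

By Ribet \cite{ribet} (see also \cite[II, Proposition~9.5]{mazur}), the algebra $\mathrm{End}_\C(J_0(p))\otimes\Q$ is the Hecke algebra. It is commutative, and the Rosati involution acts trivially on it. In particular every $f\in\cB(p)$ is an eigenvector of $\Theta$, with a real eigenvalue $\Theta(f)$.

\begin{lem}\label{norm}
If $m\ge m'$, then $\sum_{f\in\cB(p)}\big(\Theta(f)/m\big)^2\le1+g/m$.
\end{lem}

\dem The Castelnuovo--Weil formula reads $(\Theta\cdot\Theta)=2mm'-2\sum_f\Theta(f)^2$. By adjunction, and by the Hurwitz formula for $p_1$,
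\[
(\Theta\cdot\Theta)+(2g-2)(m+m')=2p_a(\Theta)-2\ge(2g-2)m.
\]
Hence $\sum_f\Theta(f)^2\le mm'+(g-1)m'$.
\qed

\begin{lem}\label{small}
If $m\le p/700$, then $\Theta=t_n$ or $\Theta=w\circ t_n$ for some $n$ prime to $p$. In particular $n\le\psi(n)=m<p$.
\end{lem}

\dem Let $T=t_2$. As $\Theta$ and $T$ commute on $J_0(p)$, for any points $x,x_0$ the effective divisors
\[
\Theta Tx+T\Theta x_0\qquad\text{and}\qquad T\Theta x+\Theta Tx_0
\]
are linearly equivalent. Their degree is $6m$, and the gonality of $X$ is at least $7(p+1)/800>6m$ by Abramovich \cite{abramovich}. So they are equal, and the divisor $\Theta Tx-T\Theta x$ does not depend on $x$. For general $x$, the supports of $\Theta Tx$ and $T\Theta x$ avoid any given finite set. Hence this divisor is zero. Thus $\Theta$ commutes on divisors with $T$, and therefore with every $t_{2^k}$, which is a polynomial in $T$.

Let $x=(E,C)$ be a point such that $E$ has complex multiplication by the maximal order of a field in which $2$ splits. Some power $\mathfrak q^h$ of a prime above $2$ has a generator congruent to $1$ modulo $p$. Its powers are cyclic endomorphisms of $E$ that preserve $C$, so $x\le t_{2^{hk}}x$ for all $k\ge1$. It follows that $\Theta x\le t_{2^{hk}}\Theta x$.

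Leaving out finitely many $x$, we may assume that $\Theta x$ contains no cusp. Let $y$ be a point of $\Theta x$. For every $k$ there is a cyclic isogeny of degree $2^{hk}$ from some point of $\Theta x$ to $y$. The same point occurs for two values of $k$. Two elliptic curves linked by cyclic isogenies of different degrees have complex multiplication, so $y$ is a CM point.

Thus $\Theta$ contains infinitely many pairs of CM points. By Andr\'e's theorem \cite{andre}, its image in $X(1)^2$ is a modular curve. Hence $\Theta$ is parametrized by $z\mapsto(z,\xi z)$ for some $\xi\in\mathrm{GL}_2^+(\Q)$, and
\[
m=[\Gamma_0(p):\Gamma_0(p)\cap\xi^{-1}\Gamma_0(p)\xi].
\]
The group $\Gamma_0(p)$ is dense in the Iwahori subgroup of $\mathrm{SL}_2(\Q_p)$ that fixes an edge $\mathfrak e$ of the Bruhat--Tits tree. The orbit of any other edge has at least $p$ elements, whereas the orbit of $\xi^{-1}\mathfrak e$ has at most $m<p$ elements. So $\xi$ preserves $\mathfrak e$. After composing with $w$ if necessary, $\xi$ fixes both ends of $\mathfrak e$.

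Scale $\xi$ to be integral and primitive. Then its determinant $n$ is prime to $p$, and its lower left entry is divisible by $p$. The primitive matrices with these properties form a single double coset of $\Gamma_0(p)$, which is that of $t_n$.
\qed

\begin{prop}\label{prime}
Let $\eps>0$, let $p$ be a prime that is large in terms of $\eps$, and let $d\le p^{1/4-\eps}$. If $(x_1,\dots,x_d)\in X_0(p)^d(\C)$ is not isolated in its fibre of $\alpha_p$, then $x_j=wx_i$ for some $i\ne j$.
\end{prop}

\dem For a correspondence $\Theta$ with $m\ge m'$, put
\[
S(\Theta)=\frac1m\sum_fW(f)\Theta(f),
\]
with $W$ as in Lemma~\ref{weight}. For the diagonal, Lemma~\ref{weight}(b) gives $S=1+O(p^{-1/4+\eps/2})$. We claim that
\begin{equation}\label{negligible}
S(\Theta)\ll p^{-1/4+\eps/2}\qquad\text{unless $\Theta$ is the diagonal or the graph of $w$.}
\end{equation}
If $m\le p/700$, this follows from Lemma~\ref{small} and Lemma~\ref{weight}(b), since $w$ acts by $-1$ on the support of $W$. If $m>p/700$, then $g/m\ll1$. In this case Lemma~\ref{norm}, Lemma~\ref{weight}(a) and the Cauchy--Schwarz inequality give $S(\Theta)\ll p^{-3/8+\eps/2}$.

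Now choose an irreducible curve in the fibre through the given point. Let $C$ be its normalization, with coordinate maps $\varphi_j:C\to X$. Then $\sum_j\varphi_j^*f=0$ for all $f\in V_p$. Renumber so that $e=\deg\varphi_1$ is the largest of the degrees.

For nonconstant $\varphi_j$, let $\Theta_j$ be the image of $(\varphi_1,\varphi_j)$, with degrees $m_j,m_j'$. The map $C\to\Theta_j$ has degree $e/m_j$, and $m_j\ge m'_j$ by the choice of $\varphi_1$. Applying $e^{-1}\varphi_{1*}$ to the relation above, we get
\[
\sum_j\Theta_j(f)/m_j=0\qquad\text{whenever }L(f,1)\ne0.
\]
Hence $\sum_jS(\Theta_j)=0$. The correspondence $\Theta_1$ is the diagonal. If no $\Theta_j$ were the graph of $w$, then (\ref{negligible}) would give $1\ll dp^{-1/4+\eps/2}\le p^{-\eps/2}$, which is false for large $p$. So $\varphi_j=w\varphi_1$ for some $j\ne1$.
\qed

\rems (1) The exception does occur: the curve of points $(x,wx)$ is contracted by $\alpha_p$. For $d\le2$, the maps to the winding quotient were studied by Parent \cite{parent} in order to bound heights.

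(2) Comparing a commutator of correspondences with the gonality is a familiar device in the study of automorphisms of modular curves, cf.\ \cite{km}. For the principle that a correspondence commuting with a Hecke operator is modular, see \cite{cu}. Moments of central values were applied to Kamienny's criterion by VanderKam \cite{vanderkam}.

\bigskip

For high powers of a fixed prime we use monodromy instead of intersection theory. Here there is no exception.

\begin{prop}\label{tower}
Let $\ell$ be a prime and $d\ge1$. For all large $k$, the preimage of $A_{\ell^k}(\Q)$ under $\alpha_{\ell^k}:X_0(\ell^k)^d\to A_{\ell^k}$ is finite.
\end{prop}

\dem Write $X_k=X_0(\ell^k)$, and let $Z_k\subset X_k^d$ be the preimage in question. Let $\rho,\beta:X_{k+1}\to X_k$ be induced by $z\mapsto z$ and $z\mapsto\ell z$. Both maps preserve $\infty$, and both pull $V_{\ell^k}$ back into $V_{\ell^{k+1}}$. So $\rho$ gives finite maps $Z_{k+1}\to Z_k$. It is therefore enough to show that some $Z_k$ is finite. Assume that none is.

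\smallskip
\emph{Step 1: passage to infinite level.}
Each $Z_k$ has finitely many irreducible components over $\C$. By K\H{o}nig's lemma we can choose one component of positive dimension for each $k$, in such a way that each maps into the previous one. Their dimensions are eventually constant, so the maps between them are eventually surjective. Lifting a curve step by step, we get irreducible curves $C_k\subset Z_k$ for $k\ge k_0$, with $C_{k+1}$ mapping onto $C_k$. Each $C_k$ is contracted by $\alpha_{\ell^k}$, because $A_{\ell^k}(\Q)$ is finite.

Let $F=\C(C_{k_0})$. The generic points of the $C_k$ define points $x_j\in\varprojlim_\rho X_k(\overline F)$ such that
\begin{equation}\label{relation}
\sum_jx_j^*f=0\quad\text{in }\Omega_{\overline F/\C},\qquad\text{for all $k$ and all }f\in V_{\ell^k}.
\end{equation}
We discard the constant $x_j$, which contribute nothing. At least one point, say $x_1$, remains. Each remaining $x_j$ is a pair $(E_j,\Lambda_j)$. Here $E_j$ is an elliptic curve with nonconstant invariant, and $\Lambda_j$ is a direct summand of rank one of its $\ell$-adic Tate module $T_j$.

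Choose a valuation of $\overline F$, trivial on $\C$, at which $x_1$ specializes to $\infty$ on every $X_k$. Embed $\overline F$ accordingly into the field of Puiseux series in a variable $t$. Let $\Sigma$ be the set of indices $j$ for which $E_j$ becomes a Tate curve and $\Lambda_j$ is its toric line $\Z_\ell(1)$. Then $1\in\Sigma$. For $j\in\Sigma$ write the Tate parameter as $q_j=u_jt^{\nu_j}+\cdots$, with $u_j\in\C^*$ and $\nu_j>0$. We have
\begin{equation}\label{qexp}
x_j^*f=\sum_{m\ge1}a_m(f)\,q_j^m\,\frac{dq_j}{q_j}\qquad(j\in\Sigma).
\end{equation}

By Dirichlet's approximation theorem there is an $n\ge1$ such that all the $u_j^n$ have positive real part. Replacing every $x_j$ by $\beta(x_j)$ preserves (\ref{relation}) and $\Sigma$, and replaces $q_j$ by $q_j^\ell$. So we may assume that $n$ is prime to $\ell$.

Finally, enlarge $F$ so that all the $E_j$ are defined over $F$ and are semistable at our valuation. Let $G=\Gal(\overline F/F)$, let $I\subset G$ be the inertia group, and let $H\subset G$ be the common stabilizer of the $\Lambda_j$ with $j\in\Sigma$. Note that $I\subset H$.

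\smallskip
\emph{Step 2: for $j\notin\Sigma$, some $\gamma\in H$ is unipotent on $T_j$ and moves $\Lambda_j$.}
If $E_j$ has multiplicative reduction, take a generator of $I$. It is unipotent, and the only line that it preserves is the toric one.

Suppose that $E_j$ has good reduction. Let $\mathfrak g$ be the Lie algebra of the image of $G$ in $\prod_{i\in\Sigma\cup\{j\}}\mathrm{SL}(T_i)$. A non-isotrivial elliptic curve has open monodromy, so $\mathfrak g$ surjects onto each factor $\mathfrak{sl}_2(\Q_\ell)$. Hence $\mathfrak g$ is semisimple, and the kernels $\mathfrak k_i$ of these projections are maximal ideals. The Lie algebra of the image of $I$ lies in $\mathfrak k_j$, but in no $\mathfrak k_i$ with $i\in\Sigma$. So $\mathfrak k_j$ differs from all these ideals, and $\bigcap_{i\in\Sigma}\mathfrak k_i$ surjects onto the $j$-th factor. Therefore $H$ has open image in $\mathrm{SL}(T_j)$, and $\gamma$ exists.

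\smallskip
\emph{Step 3: removing the indices outside $\Sigma$.}
Let $j\notin\Sigma$ and let $\gamma$ be as in Step 2. For a generator $P$ of $\Lambda_j$ we can write $\gamma P-P=aP+\ell^bP'$, where $(P,P')$ is a basis of $T_j$. Let $k\ge b+2$ and $s=r\ell^{k-1-b}$. Then
\[
\gamma^sP=(1+sa)P+r\ell^{k-1}P',
\]
and modulo $\ell^k$ this vector generates the same subgroup as $P+r\ell^{k-1}P'$. So for $r=0,\dots,\ell-1$ the points $\gamma^sx_j\in X_k(\overline F)$ make up a whole fibre of $\rho:X_k\to X_{k-1}$. A newform $f\in\cB(\ell^k)$ has trace zero under $\rho$. Hence $\sum_r\gamma^s(x_j^*f)=0$, and the average of $x_j^*f$ over $H$ is zero.

On the other hand, $H$ fixes $x_j^*f$ for $j\in\Sigma$. Averaging (\ref{relation}) over $H$, we obtain for all large $k$
\begin{equation}\label{cuspidal}
\sum_{j\in\Sigma}x_j^*f=0\qquad\text{for all }f\in\cB(\ell^k)\text{ with }L(f,1)\ne0.
\end{equation}

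\emph{Step 4: the contradiction.}
Let $\nu=\min_{j\in\Sigma}\nu_j$. Let $b_m$ be the coefficient of $t^{n\nu}\,dt/t$ in $\sum_{j\in\Sigma}q_j^m\,dq_j/q_j$. Then $b_m=0$ for $m>n$, and
\[
b_n=\nu\sum_{\nu_j=\nu}u_j^n\ne0.
\]
By (\ref{qexp}) and (\ref{cuspidal}), we have $L(f,1)\sum_{m\le n}b_ma_m(f)=0$ for all $f\in\cB(\ell^k)$. The terms with $\ell\mid m$ vanish, since $a_\ell(f)=0$. Multiply by $\omega_fa_r(f)$, where $r\mid n$, sum over $f$, and let $k\to\infty$. Lemma~\ref{moment} gives
\[
\sum_{m\le n,\ \ell\nmid m}b_mD(m,r)=0\qquad\text{for all }r\mid n.
\]
Now $\sum_{r\mid n}\mu(n/r)D(m,r)$ equals $n$ if $n\mid m$, and $0$ otherwise. Hence $nb_n=0$, a contradiction.
\qed


\section{Results over number fields}

The following lemma extends \cite[Proposition~3.6]{stoll}, with the same proof.

\begin{lem}\label{separate}
Let $X$ be a curve of positive genus with a rational point over a number field $L$. Let $(P_i,Q_i)$, for $1\le i\le r$, be pairs of Selmer points. Assume that at each finite place $u$ we have $P_{i,u}=Q_{i,u}$ for some $i$. Then $P_i=Q_i$ for some $i$.
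\end{lem}

\dem Let $c_i\in\Sel(L,J)$ be the difference of the classes attached to $P_i$ and $Q_i$. Its localization at $u$ vanishes if and only if $P_{i,u}=Q_{i,u}$. Suppose that all the $c_i$ are nonzero. We will find a place at which none of them vanishes.

A nonzero torsion class is a point of $J(L)$, so it vanishes at no finite place. We may therefore assume that all the $c_i$ have infinite order. Put $L_n=L(J[n])$. By a theorem of Serre, there is an integer $b\ge1$ that kills $H^1(\Gal(L_n/L),J[n])$ for every $n$; see \cite[Lemma~3.1]{stoll}. Choose $n$ such that each $c_i$ has order greater than $br$ in $H^1(L,J[n])$.

The restriction of $c_i$ to $L_n$ is then a homomorphism $\Gamma_{L_n}\to J[n]$ whose kernel has index greater than $r$. These $r$ kernels cannot cover $\Gamma_{L_n}$. By Chebotarev's theorem, there is a finite place of $L$ that splits completely in $L_n$ and whose Frobenius lies in none of them. No $c_i$ vanishes at this place.
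\qed

From now on let $[K:\Q]=d$. Let $L$ be a finite Galois extension of $\Q$ that contains the conjugates of $K$, and let $\sigma_1,\dots,\sigma_d$ be the embeddings of $K$ into $L$. If $X$ is defined over $\Q$, then $\Gal(L/\Q)$ acts on $\prod_{u\nmid\infty}X(L_u)$. A Selmer point $P$ over $K$ gives Selmer points $\sigma_iP$ over $L$, and $\sigma_iP$ is fixed by $\Gal(L/\sigma_iK)$.

\begin{lem}\label{trace}
Let $P$ be a Selmer point of $X_0(N)$ over $K$. There is a point $a\in A_N(\Q)$ such that $\alpha_N\big((\sigma_1P)_u,\dots,(\sigma_dP)_u\big)=a$ for every finite place $u$ of $L$.
\end{lem}

\dem Let $c\in\Sel(K,A_N)$ be the image of the class attached to $P$. The left hand side is the localization of $\sum_i\sigma_i(c)=\mathrm{res}_{L/\Q}\,\mathrm{cor}_{K/\Q}(c)$. Corestriction respects the local conditions, since on local points it is the trace. Hence $a=\mathrm{cor}_{K/\Q}(c)$ lies in $\Sel(\Q,A_N)=A_N(\Q)$.
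\qed

\begin{prop}\label{arithprime}
Let $\eps$, $p$ and $d$ be as in Proposition~\ref{prime}. Then $X_1(p)$ is excellent over $K$. If no subfield of $K$ has an automorphism of order $2$, then $X_0(p)$ is excellent over $K$.
\end{prop}

\dem Let $P$ be a Selmer point of $X_0(p)$ over $K$, and let $a$ be as in Lemma~\ref{trace}. Let $Z\subset X_0(p)$ be a finite $\Q$-subscheme that contains the coordinates of the isolated points of $\alpha_p^{-1}(a)$. Enlarge $L$ so that it splits $Z$ and contains a primitive $p$-th root of unity $\zeta$.

By Proposition~\ref{prime}, at each finite place $u$ either $(\sigma_1P)_u\in Z(L)$, or $(\sigma_jP)_u=w(\sigma_iP)_u$ for some $i\ne j$. These are finitely many equalities between Selmer points. By Lemma~\ref{separate}, one of the following holds:
\begin{enumerate}
\item[(A)] $P_v\in Z(K_v)$ for all finite places $v$ of $K$;
\item[(B)] $\sigma_jP=w\,\sigma_iP$ for some $i\ne j$.
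\end{enumerate}

Suppose first that $P$ is the finite part of a point of $X_0(p)(\bA_K)^{\Br}_\bullet$, and that no subfield of $K$ has an automorphism of order $2$. In case (A) we conclude by ($\ast$). In case (B), identify $K$ with $\sigma_iK$. Then $\gamma P=wP$ for some $\gamma\in\Gal(L/\Q)$. Let $H\supset\Gal(L/K)$ be the stabilizer of $P$. Since $w$ is an involution defined over $\Q$, the element $\gamma$ normalizes $H$ and $\gamma^2\in H$. Thus $\gamma$ induces an automorphism of order at most $2$ of the subfield $L^H$ of $K$. By hypothesis it is trivial, so $\gamma\in H$ and $P=wP$. We conclude by ($\ast$), applied to the fixed points of $w$.

Now let $K$ be arbitrary. Let $Q$ be the finite part of a point of $X_1(p)(\bA_K)^{\Br}_\bullet$, and let $P$ be its image on $X_0(p)$. In case (A) we apply ($\ast$) to the preimage of $Z$. Assume that (B) holds.

The map $X_1(p)\to X_0(p)$ is the quotient by the diamond operators $\langle b\rangle$. These are defined over $\Q$ and give a faithful action of $(\Z/p)^*/\{\pm1\}$. The involution $w$ lifts to an automorphism $w_\zeta$ of $X_1(p)$ over $\Q(\zeta)$. It sends $(E,R)$ to $(E/\langle R\rangle,R')$, where the Weil pairing of $R$ and $R'$ is $\zeta$. If $\gamma\zeta=\zeta^b$, then the conjugate of $w_\zeta$ by $\gamma$ is $w_{\zeta^b}=\langle b\rangle w_\zeta$.

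By (B), at each finite place the points $\sigma_jQ$ and $w_\zeta\sigma_iQ$ differ by a diamond operator. By Lemma~\ref{separate}, there is a single $c$ such that
\[
\sigma_jQ=\langle c\rangle w_\zeta\,\sigma_iQ.
\]
The compositum $M=\sigma_iK\cdot\sigma_jK$ has degree at most $d^2<(p-1)/2$. So some $\gamma\in\Gal(L/M)$ sends $\zeta$ to $\zeta^b$ with $b\not\equiv\pm1$. Applying $\gamma$ to the last equality gives $\sigma_jQ=\langle b\rangle\sigma_jQ$. Hence every $Q_v$ lies in the finite scheme of fixed points of $\langle b\rangle$, and ($\ast$) applies once more.
\qed

\begin{theo}\label{main}
For every $d\ge1$ there is an integer $N_0(d)$ such that the following holds for all $N\ge N_0(d)$ and all number fields $K$ of degree at most $d$.
\begin{enumerate}
\item[(i)] We have $X_1(N)(\bA_K)^{\Br}_\bullet=X_1(N)(K)$.
\item[(ii)] We have $X_0(N)(\bA_K)^{\Br}_\bullet=X_0(N)(K)$, provided that no subfield of $K$ has an automorphism of order $2$. This is the case if $[K:\Q]$ is odd.
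\end{enumerate}
Moreover, for every $\eps>0$ there is a constant $C_\eps$ such that (i) and (ii) hold whenever $N$ has a prime factor $p\ge C_\eps d^{4+\eps}$.
\end{theo}

\dem Excellence passes to covers. So the last assertion follows from Proposition~\ref{arithprime}.

Let $\ell<C_1d^5$ be a prime. Choose $k(\ell)$ such that $X_0(\ell^{k(\ell)})$ has genus at least $2$ and the conclusion of Proposition~\ref{tower} holds for $k=k(\ell)$ and all degrees up to $d$. By Lemma~\ref{trace}, the components of a Selmer point of $X_0(\ell^{k(\ell)})$ over $K$ all lie in one finite subscheme. By ($\ast$), this curve is excellent over every number field of degree at most $d$.

Let $N_0(d)$ be the product of the numbers $\ell^{k(\ell)}$ for $\ell<C_1d^5$. An integer $N\ge N_0(d)$ either has a prime factor $p\ge C_1d^5$, or is divisible by one of the $\ell^{k(\ell)}$. In the second case both $X_1(N)$ and $X_0(N)$ dominate $X_0(\ell^{k(\ell)})$.
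\qed

\rems (1) We do not expect Stoll's criterion to apply to all these curves. Let $K$ be a cubic field with one real place, and let $p$ split completely in $K$. If $f\in\cB(p)$ has root number $+1$ over $\Q$, then $a_p(f)=1$, and its root number over $K$ is $(-1)^2(-1)^3=-1$. The Birch and Swinnerton-Dyer conjecture therefore predicts that every simple factor of $J_0(p)$ has positive rank over $K$. Still, $X_0(p)$ is excellent over $K$ for large $p$.

(2) We do not know how to remove the hypothesis in (ii). Over a quadratic field, case (B) above leads to adelic points of $X_0(p)/w$ over $\Q$, and all the newforms that occur in the Jacobian of this curve have root number $-1$.

(3) The proof of Proposition~\ref{tower} gives no value for $k(\ell)$. So we have no explicit bound for $N_0(d)$.


\section{Anabelian applications}

A section of (\ref{fund}) is a {\bf Selmer section} if, for every place $v$, its restriction to $\Gamma_{K_v}$ comes from a point of $X(K_v)$. The passage from Theorem~\ref{main} to sections uses two results of Harari--Stix and the usual limit argument over neighbourhoods, which goes back to Nakamura and Tamagawa.

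\begin{theo}\label{sections}
Let $K$ be a number field of degree at most $d$, and let $N\ge N_0(d)$. Let $X/K$ be a curve of genus at least $2$ with a nonconstant $K$-morphism to $X_1(N)$. If no subfield of $K$ has an automorphism of order $2$, we may replace $X_1(N)$ by $X_0(N)$. Then:
\begin{enumerate}
\item[(i)] every Selmer section of (\ref{fund}) comes from a point of $X(K)$;
\item[(ii)] the birational section conjecture holds for $X$ over $K$.
\end{enumerate}
\end{theo}

\dem Let $s$ be a Selmer section. An open subgroup of $\pi_1(X)$ that contains the image of $s$ defines a geometrically connected \'etale cover $X'\to X$. The local points of $s$ lift to $X'$, so $s$ is a Selmer section of $X'$. The local points of a Selmer section survive every torsor under a finite group scheme \cite[Theorem~2.1]{hs}. Hence $X'(\bA_K)^{\Br}_\bullet\ne\emptyset$.

By Theorem~\ref{main}, the curve $X'$ is excellent. So $X'(K)$ is nonempty, and it is finite by Faltings \cite{faltings}. The inverse limit of the sets $X'(K)$ is therefore nonempty. If $x\in X(K)$ lies below a point of this limit, then the section of $x$ is conjugate to $s$. This proves (i).

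Now let $s$ be a section of $\Gamma_{K(X)}\to\Gamma_K$. An open subgroup that contains its image defines a branched cover $X'\to X$ with a birational section. Such a curve satisfies $X'(\bA_K)^{\Br}_\bullet\ne\emptyset$ by \cite[Theorem~3.2]{hs}, which relies on Koenigsmann's local theorem. Again each $X'(K)$ is finite and nonempty. A point of the inverse limit is a place of the fixed field of $s(\Gamma_K)$ with residue field $K$. So $s(\Gamma_K)$ lies in a decomposition group of a point of $X(K)$.
\qed

\begin{cor}\label{full}
Grant the $p$-adic section conjecture for proper curves, as proved in the preprint \cite[Theorem~1.1]{openai}. Then Grothendieck's section conjecture holds for all the curves $X/K$ of Theorem~\ref{sections}. In particular, if $N$ is large in terms of $[K:\Q]$, then the conjugacy classes of sections for $X_1(N)$ over $K$ correspond bijectively to its $K$-rational cusps.
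\end{cor}

\dem By \cite{openai} at the finite places, and by the real section conjecture \cite[Corollary~3.13]{mochizuki}, every section is a Selmer section. So it comes from a rational point, by Theorem~\ref{sections}. Distinct rational points give distinct classes, as was known to Grothendieck \cite{letter}. For large $N$, all points of $X_1(N)(K)$ are cusps by Merel's theorem \cite{merel}.
\qed

\rem Over any number field $K$, every curve $Y$ with a rational point $y$ has a finite branched cover that has a rational point above $y$ and satisfies the hypotheses of Theorem~\ref{sections}. Indeed, take $N$ large and a rational cusp $c$ of $X_1(N)$. Choose a function $h$ on $X_1(N)$ with $h(c)=0$ that is unramified over $0$ and $\infty$, and a nonconstant function $f$ on $Y$ with $f(y)=0$. After scaling $f$, the branch loci of $f$ and $h$ are disjoint. The fibre product of $f$ and $h$ is then smooth and geometrically connected, and it contains the point $(y,c)$. Earlier examples for the birational section conjecture over an arbitrary number field \cite[\S3]{hs} were conditional on the finiteness of Tate--Shafarevich groups.


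\end{document}
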